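# The Eisenbud–Goto bound holds for all but finitely many simplicial toric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $V_0$ such that every simplicial projective toric variety of degree at least $V_0$ satisfies the Eisenbud–Goto bound $\operatorname{reg}\le\deg-\operatorname{codim}$. There is no restriction on the dimension, codimension, singularities or field. Up to taking cones, this leaves only finitely many varieties in all dimensions together. We also prove $\operatorname{reg}\le 76\deg$ with no exceptions. Both results improve the known stabilization thresholds for iterated sumsets in a simplex.

## 1. Introduction

Let $\mathcal A\subset\mathbb Z^d$ be a finite set whose differences generate $\mathbb Z^d$. Let $B$ be the monoid generated by $\mathcal A\times\{1\}$, and let $R=\Bbbk[B]$ for a field $\Bbbk$. Then $R$ is the coordinate ring of a projective toric variety, not necessarily normal, whose degree and codimension are
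$$V=d!\operatorname{vol}(\operatorname{conv}\mathcal A),\qquad c=|\mathcal A|-d-1 .$$
The Eisenbud–Goto conjecture [5] predicts that the Castelnuovo–Mumford regularity satisfies
$$\operatorname{reg}R\le V-c. \tag{EG}$$
McCullough and Peeva [13] disproved the conjecture for general varieties. It is open for toric varieties [2], even in the *simplicial* case, where $\operatorname{conv}\mathcal A$ is a simplex.

**Previous results.** The bound (EG) is known for curves (Gruson–Lazarsfeld–Peskine [9]; see also [15]), for Cohen–Macaulay rings [5], and for toric varieties of codimension two (Peeva–Sturmfels [17]). In the simplicial case it is also known for:

- smooth varieties (Herzog–Hibi [10]);
- seminormal rings (Nitsche [14]);
- varieties of dimension at least three with one singular point (García-Marco–Gimenez–González-Sánchez [6]);
- some further special classes [11, 15].

For arbitrary simplicial $R$, the bounds of Hoa and Stückrad [11] lose a factor of the dimension or the codimension: they are of order $d(V-c)$ and $cV$. For all toric varieties, Caviglia and Hilmer [2] recently obtained the bound $V^V(V-1)$ in terms of the degree alone.

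**New results.** From now on $\operatorname{conv}\mathcal A$ is a simplex.

**Theorem A.** *There is an absolute constant $V_0$ such that $\operatorname{reg}R\le V-c$ whenever $V\ge V_0$. Consequently, up to taking cones, at most finitely many simplicial projective toric varieties violate* (EG).

**Theorem B.** *In all cases, $\operatorname{reg}R\le 76V$.*

Theorem A is sharp, since equality holds when $c=1$. Its proof uses a compactness argument and does not give a numerical value of $V_0$. We do not settle the finitely many remaining cases, and we do not treat non-simplicial varieties.

There is an application to sumsets. For large $N$, the size of the $N$-fold sumset $N\mathcal A$ equals Khovanskii's polynomial, and
$$N\mathcal A=\bigcap_{v\text{ a vertex}}\bigl(Nv+\langle\mathcal A-v\rangle\bigr), \tag{1}$$
where $\langle\cdot\rangle$ denotes the generated monoid. For simplices, the best general thresholds for these two statements are of order $(d+1)V$ (Curran–Goldmakher [4], Granville–Shakan–Walker [7]). Granville, Smith and Walker [8] expect $N\ge V$ to suffice.

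**Corollary C.** *Both statements hold for $N\ge76V$. If $V\ge V_0$, they hold for $N\ge V-|\mathcal A|+d+1$.*

**Method.** We start from the idea with which Chen, Hu, Mao and Zhang [3] sharpened the Erdős–Graham bound for the Frobenius number. They use Kneser's theorem to cover a finite group by sums of controlled cost. When a subgroup obstructs this, they solve the problem in the quotient and then correct once inside the subgroup. The obstruction that requires extra summands also makes those summands cheap.

Lemmas 4 and 5 adapt this trade-off to vector-valued costs, with the multidegree of a syzygy as the budget. An additive energy argument then removes all dependence on the dimension (Section 4). Sections 5 and 6 obtain the exact bound.

We use two classical additive results.

- **Kneser's theorem** [12]. If $X$ is a nonempty subset of a finite abelian group and $H'$ is the stabilizer of the $\tau$-fold sumset $\tau X$, then $|\tau X|\ge\tau|X+H'|-(\tau-1)|H'|$.
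- **Olson's theorem** [16]. A $p$-element subset of an abelian group with no nonempty zero-sum subset has at least $p^2/9$ distinct subset sums.

## 2. Words and syzygies

Put $n=d+1$ and use barycentric coordinates. The vertices become the unit vectors $e_1,\dots,e_n$. The other $c$ generators of $B$ form a set $A\subset[0,1)^n$, and we call them *letters*. Write $|u|$ for the sum of the coordinates of a vector $u$, so that $|a|=1$ for each letter $a$. Inequalities between vectors are coordinatewise.

The group $G=\mathbb ZB/\mathbb Z^n$ has order $V$. We write $[u]$ for the class of $u$ in $G$, and $\equiv$ for congruence modulo $\mathbb Z^n$. The set $\bar A=\{[a]:a\in A\cup\{0\}\}$ has $c+1$ elements. We will often use the following observation:
$$\text{if }u\equiv v\text{ and }u_j<v_j+1,\text{ then }u_j\le v_j. \tag{2}$$
In particular, if $u\ge0$ and $u\equiv a$ with $a\in A\cup\{0\}$, then $a\le u$.

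The case $c=0$ is trivial. If all letters vanish in some coordinate, the variety is a cone, and deleting that coordinate changes none of $\operatorname{reg}R$, $V$, $c$. We therefore assume:
$$\text{every coordinate is nonzero on some letter.} \tag{3}$$
It follows that if the classes of some letters generate $G$, then every coordinate is nonzero on one of those letters. Also, a nonzero coordinate of a letter is at least $1/V$, so $n\le cV<V^2$. Hence only finitely many configurations satisfy (3) for each $V$.

A *word* is a multiset of letters, identified with its multiplicity vector $x\in\mathbb N^A$. We write $a^K$ for $K$ copies of $a$. A word has a *weight* $w(x)=\sum_a x_aa$, a *length* $|x|=|w(x)|$, and a *class* $[x]=[w(x)]$. Let $\Sigma(x)$ be the set of classes of its subwords.

A word $x$ is *reduced* if there is no word $y$ with $[y]=[x]$, $w(y)\le w(x)$ and $w(y)\ne w(x)$. Parts (a) and (b) of the next lemma go back to [11].

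**Lemma 1.** *Let $x$ be reduced.*

*(a) Every subword of $x$ is reduced. Nonempty subwords have nonzero class, and subwords of length at least two have class outside $\bar A$.*

*(b) $|\Sigma(x)\setminus\bar A|\ge|x|-1$. In particular, $|x|\le V-c$.*

*(c) If $x$ has $p$ distinct letters and $x_a=K\ge1$, then $p(K+1)\le V$.*

*Proof.* (a) Lowering the weight of a subword lowers the weight of $x$. The other assertions follow from (2).

(b) Order the letters of $x$. By (a), the prefixes have distinct classes, and those of length at least two lie outside $\bar A$.

(c) Consider the subwords $ba^i$, where $0\le i\le K$ and $b$ is either empty or a letter of $x$ other than $a$. If $[ba^i]=[b'a^{i'}]$ with $i\ge i'$, then $[ba^{i-i'}]=[b']\in\bar A$. By (a), this forces $i=i'$ and $b=b'$. So these $p(K+1)$ subwords have distinct classes. ∎

For $m\in B$, define the *fiber*, and the *tight set* of a word in it, by
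$$\mathcal F=\{x:[x]=[m],\ w(x)\le m\},\qquad T(x)=\{j:w_j(x)=m_j\}.$$
Call $m$ *critical* if every coordinate belongs to an inclusion-minimal member of $\{T(x):x\in\mathcal F\}$.

**Lemma 2.** *If $D\ge V-c$ and every critical $m$ satisfies $|m|\le D+1$, then $\operatorname{reg}R\le D$.*

*Proof.* The ring $R$ is finite over the polynomial subring $P=\Bbbk[\mathbb N^n]$. Regularity is determined by local cohomology, so it can be computed over $P$:
$$\operatorname{reg}R=\max\{|m|-i:\operatorname{Tor}^P_i(R,\Bbbk)_m\ne0\}.$$
The Koszul complex gives the standard identification (cf. [1])
$$\operatorname{Tor}^P_i(R,\Bbbk)_m=\widetilde H_{i-1}(\Delta_m;\Bbbk),\qquad \Delta_m=\Bigl\{F\subseteq\{1,\dots,n\}:m-\sum_{j\in F}e_j\in B\Bigr\}.$$
If $\operatorname{Tor}_0$ is nonzero in degree $m$, then $m$ is the weight of a reduced word, so $|m|\le V-c$.

A set $F$ is a face of $\Delta_m$ exactly when it is disjoint from some $T(x)$. Thus the facets are the complements of the minimal tight sets. If $m$ is not critical, some coordinate lies in every facet, and $\Delta_m$ is a cone. So a nonzero $\operatorname{Tor}_i$ with $i\ge1$ forces $m$ to be critical, and then $|m|-i\le D$. ∎

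**From now on $m$ is critical.** For each $j$, choose $x^j\in\mathcal F$ whose tight set is minimal and contains $j$. Lowering the weight cannot enlarge the tight set, so we may take $x^j$ reduced. Thus $w_j(x^j)=m_j$, and
$$\text{no }z\in\mathcal F\text{ satisfies }T(z)\subseteq T(x^j)\setminus\{j\}. \tag{4}$$
In particular, no tight set is empty.

## 3. Few classes are cheap

We first recall a standard consequence of Kneser's theorem.

**Lemma 3.** *If $0\in X$ and $X$ generates the finite abelian group $H$, then $\tau X=H$ for $\tau=\lfloor2|H|/|X|\rfloor$.*

*Proof.* Otherwise the stabilizer $H'$ of $\tau X$ is proper, so $|X+H'|\ge2|H'|$. Kneser's theorem then gives $|\tau X|\ge(\tau+1)|X+H'|/2>|H|$, which is impossible. ∎

For $U\subseteq A$, call a coordinate *active for $U$* if it is nonzero on some letter of $U$.

**Lemma 4.** *Let $\emptyset\ne U\subseteq A$, let $H$ be generated by the classes of $U$, and put $q=[G:H]$. It is impossible that every element of $H$ is the class of a word $y$ in the letters of $U$ satisfying*
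$$w_j(y)+q-1<m_j\quad\text{for all active }j.$$

*Proof.* Suppose that it is so, and fix an active $j$. Any word of length at least $q$ has a nonempty subword with class in $H$, since two of its prefixes agree modulo $H$. Deleting such subwords from $x^j$ leaves a subword $z$ with $|z|\le q-1$ and $[m]-[z]\in H$.

Append to $z$ a word $y$ as in the statement, of class $[m]-[z]$. The result has class $[m]$. Its weight is strictly less than $m$ in every active coordinate, and at most $w(x^j)$ in every other coordinate. This contradicts (4). ∎

For real $t>0$, put $S_t=\{[x]:w(x)\le m/t\}$.

**Lemma 5.** *If $S_t\ne\{0\}$, then $|S_t|<4V/t$.*

*Proof.* Let $U=\{a\in A:a\le m/t\}$, and define $H$ and $q$ as in Lemma 4. Then $S_t$ generates $H$. Suppose that $|S_t|\ge4V/t$. By Lemma 3, every element of $H$ is the class of a word $y$ in $U$ with
$$w(y)\le\frac{2|H|}{|S_t|}\cdot\frac mt\le\frac m{2q}.$$

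Let $j$ be active. The $j$th coordinate modulo $1$ is a nontrivial homomorphism $H\to\mathbb R/\mathbb Z$, so it takes a value in $[1/2,1)$. Hence $m_j/(2q)\ge1/2$, that is, $m_j\ge q$. Therefore
$$m_j-\frac{m_j}{2q}\ge q-\frac12>q-1,$$
contradicting Lemma 4. ∎

This is the trade-off described in the introduction. A larger index $q$ requires more summands in the quotient, but it also forces each of them to be small relative to the budget in every active coordinate.

## 4. A bound independent of the dimension

For a reduced $x\in\mathcal F$ and an integer $t\ge1$, let $D_t(x)=\{a:x_a\ge t\}$. The classes of these letters form a zero-sum-free set whose subset sums lie in $S_t$. Olson's theorem and Lemma 5 give
$$|D_t(x)|\le3\sqrt{4V/t}. \tag{5}$$
Summing over $t$, we obtain
$$|x|\le12\sqrt{V\max_a x_a}. \tag{6}$$

Define
$$R_t=\sum_{j=1}^n\ \sum_{a\in D_t(x^j)}a_j .$$
Since $m_j=w_j(x^j)$, we have $|m|=\sum_{t=1}^VR_t$.

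**Lemma 6.** *With $N=4V/t$, we have $R_t\le\min\{N,\,9N^{5/6}\}$.*

*Proof.* Let $U=\bigcup_jD_t(x^j)$, which we may assume is nonempty. Its classes lie in $S_t$, so $|U|\le N$. For $a\in U$, put $J_a=\{j:a\in D_t(x^j)\}$, and write $u(J)=\sum_{j\in J}u_j$. Then
$$R_t=\sum_{a\in U}a(J_a)\le N.$$
By (5), each coordinate lies in at most $p=3\sqrt N$ of the sets $J_a$.

Put $\eta=3N^{-1/6}$. If $\eta>1$, then $R_t\le N<3N^{5/6}$. So assume $\eta\le1$. Let $W=\{a\in U:a(J_a)\ge\eta\}$ and $k=|W|$. Then $R_t\le\eta N+k$.

For $a,b\in W$, say that $b$ *meets* $a$ if $b(J_a)\ge\eta/2$. Since $\sum_ab(J_a)\le p$, each $b$ meets at most $2p/\eta$ letters.

We count the quadruples in $W^4$ with $a+a'\equiv b+b'$. All sums of two elements of $W$ have class in $S_{t/2}$, which has at most $2N$ elements. By Cauchy–Schwarz, there are at least $k^4/(2N)$ such quadruples.

Consider one in which none of $a',b,b'$ meets $a$, and none of $a,b,b'$ meets $a'$. The integer vector $u=a+a'-b-b'$ has $u(J_a)>0$, so $u_j\ge1$ for some $j\in J_a$. Thus $a_j+a'_j\ge1$ and $a'_j<1/2<a_j$. Symmetrically, there is $j'$ with $a_{j'}+a'_{j'}\ge1$ and $a_{j'}<1/2$. So $j\ne j'$. Since $|a+a'|=2$, we get $a+a'=e_j+e_{j'}\equiv0$. There are at most $k^2$ such quadruples.

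Every other quadruple satisfies one of six meeting relations. Three entries determine the fourth, so each relation accounts for at most $2pk^2/\eta$ quadruples. Hence
$$\frac{k^4}{2N}\le k^2+\frac{12pk^2}{\eta}\le\frac{13pk^2}{\eta}.$$
This gives $k^2\le26N^{5/3}$, and so $R_t\le(3+\sqrt{26})N^{5/6}\le9N^{5/6}$. ∎

For $0<\delta<1$, it follows that
$$\sum_j\ \sum_{a:\,x^j_a\le\delta V}x^j_a\,a_j\ \le\ \sum_{t\le\delta V}R_t\ \le\ 54\cdot4^{5/6}\delta^{1/6}V\ \le\ 172\,\delta^{1/6}V. \tag{7}$$

**Proof of Theorem B.** Take $\delta=7^{-6}$, and use $R_t\le4V/t$ for $t>\delta V$. Every critical $m$ satisfies
$$|m|\le\tfrac{172}{7}V+4(1+6\ln7)V<76V. \tag{8}$$
Now apply Lemma 2. ∎

## 5. Two further estimates

The first estimate gives the exact bound when one letter dominates.

**Proposition 7.** *If a reduced $x\in\mathcal F$ contains a letter at least $3V/4$ times, then $|m|\le V-c+1$.*

*Proof.* By Lemma 1(c), $x=a^K$ with $K\ge3V/4$. The order of $[a]$ exceeds $K$, so $[a]$ generates $G$. By (3), all coordinates of $a$ are positive. Put $h=V-K$, so that $1\le h\le K/3$.

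The classes $2[a],\dots,K[a]$ lie outside $\bar A$. So each of the other $c-1$ letters has the form
$$b_s=\lceil sa\rceil-sa,\qquad 1\le s<h,$$
where the ceiling is taken coordinatewise. Give $b_s$ the *value* $s$ and give $a$ the value $-1$. Extend values additively to words. A word of value $v$ has class $-v[a]$, and $[m]=-h[a]$.

Call a coordinate $l$ *thin* if $sa_l<1/2$ for some letter $b_s$. In that case the letter $b_s$ with the least $s$ has $l$th coordinate greater than $1/2$. So there is at most one thin coordinate.

If every $x^j$ equals $x$, then $|m|=K\le V-c$. Otherwise, let $y\ne x$ be any reduced word in $\mathcal F$. It contains some $b_s$. It has fewer than $s$ copies of $a$, since $[b_sa^s]=0$. Its value is therefore positive and congruent to $h$ modulo $V$, hence at least $h$.

Choose an inclusion-minimal subword $b_{s_1}\cdots b_{s_r}$ of $y$ with $\sum s_k\ge h$. Put
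$$i=\sum_k s_k-h,\qquad y'=b_{s_1}\cdots b_{s_r}a^i.$$
Then $y'$ has value $h$. By minimality, $0\le i<s_k$ for every $k$, and so $\sum s_k<2h$. For each coordinate $l$ there are two cases.

- If $s_ka_l\ge1/2$ for all $k$, then $\lceil s_ka_l\rceil\le2s_ka_l$. Hence
$$w_l(y')=\sum_k\lceil s_ka_l\rceil-ha_l<3ha_l\le Ka_l\le m_l.$$
- Otherwise $l$ is thin and $ia_l<1/2$. Then $w_l(y')<w_l(y)+1$, so $w_l(y')\le w_l(y)$ by (2).

Thus $y'\in\mathcal F$. Its tight set is nonempty, so the thin coordinate $l$ exists and $T(y')=\{l\}\subseteq T(y)$. Apply this to any $x^j\ne x$. By (4), we must have $j=l$. Consequently,
$$m_j=Ka_j\quad\text{for all }j\ne l. \tag{9}$$

Now let $z$ be a shortest word of value $h$ with $w(z)\le w(y')$. Then $z\in\mathcal F$ and $T(z)=\{l\}$. No nonempty subword of $z$ has value $0$, since it could be deleted. No subword of length at least two has the value of a letter $b_s$, since by (2) it could be replaced by that letter.

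Order $z$ as follows: first one letter $b_s$, then all copies of $a$ (there are fewer than $s$), then the remaining letters. The nonempty prefixes have distinct values in $[1,h]$. Those of length at least two avoid the values of the $c-1$ letters other than $a$. So $|z|-1\le h-(c-1)$.

Finally, $m_l-Ka_l=w_l(z)-Ka_l$ is an integer strictly less than $|z|$, so it is at most $h-c+1$. By (9), $|m|\le K+h-c+1=V-c+1$. ∎

The second estimate shows that, except for curves, many classes do not contain a letter.

**Lemma 8.** *If $n\ge3$ and $H$ is a proper subgroup of $G$, then*
$$|G\setminus(H\cup\bar A)|\ge V/8-\sqrt V(\log_2V)^2 .$$

*Proof.* For $j\ne l$, let $E_{jl}$ be the subgroup of classes that are integral outside the coordinates $j,l$. It is proper by (3). Its nonzero elements are nonintegral in both coordinates, because coordinate sums are integers.

Form the graph whose edges are the pairs $jl$ with $E_{jl}\ne0$. Looking at leaves shows that the subgroups belonging to any forest form a direct sum. So a spanning forest has at most $\log_2V$ edges. The graph therefore has at most $2\log_2V$ nonisolated vertices, and at most $2(\log_2V)^2$ edges. Since any two edges form a forest, all the $E_{jl}$ except a largest one, $E$, have order at most $\sqrt V$.

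Because $|H\cap E|\ge|H||E|/V$,
$$|G\setminus(H\cup E)|\ge V\Bigl(1-\frac{|H|}V\Bigr)\Bigl(1-\frac{|E|}V\Bigr)\ge\frac V4 .$$
Hence the symmetric set $Z=G\setminus(H\cup\bigcup E_{jl})$ has at least $V/4-2\sqrt V(\log_2V)^2$ elements.

If letters $a,b$ satisfy $a+b\equiv0$, then $a+b=e_j+e_l$ with $j\ne l$, so $[a]\in E_{jl}$. Thus for $g\in Z$, the elements $g$ and $-g$ cannot both lie in $\bar A$. At least half of $Z$ lies outside $\bar A$. ∎

## 6. Proof of Theorem A

The case $n=2$ is the known case of curves [9, 15]. Suppose the first assertion of Theorem A is false. By Lemma 2, there is a sequence of configurations satisfying (3), with $n\ge3$ and $V\to\infty$, each having a critical $m$ with $|m|\ge V-c+2$.

We suppress the sequence index and pass to subsequences freely. "Fixed" means independent of the term of the sequence. Assertions are made for all sufficiently late terms. The number $n$ need not be bounded.

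Lemma 8 with $H=0$ gives $V-c\ge V/9$. Proposition 7 gives
$$x_a<3V/4\quad\text{for every reduced }x\in\mathcal F\text{ and every letter }a. \tag{10}$$
Fix $\varepsilon=10^{-5}$.

### 6.1. A rank-one model for heavy letters

Call a letter, chosen in each term, *heavy* if for some fixed $\kappa>0$ it occurs at least $\kappa V$ times in a reduced word of $\mathcal F$. Such a letter satisfies $a\le m/(\kappa V)$, and its class has order greater than $\kappa V$.

Let $U$ be a nonempty set of heavy letters, labelled by a fixed finite set. Let $H\le G$ be generated by their classes. By a diagonal argument, we may assume that each $r\in\mathbb Z^U$ satisfies $\sum r_a[a]=0$ either in all late terms or in no late term. The vectors of the first kind form a fixed subgroup $L$. Put $\Gamma=\mathbb Z^U/L$.

As $L$ is finitely generated, late terms have a natural surjection $\pi:\Gamma\to H$. It is eventually injective on any fixed finite subset of $\Gamma$.

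Each letter has infinite order in $\Gamma$. For fixed $s$, the words in $U$ of length at most $s$ have classes in $S_{\kappa V/s}$. By Lemma 5, they represent at most $4s/\kappa$ elements of $H$, and hence of $\Gamma$. Two independent letters would give quadratically many elements. So $\Gamma$ has rank one.

Fix a surjection $\varphi:\Gamma\to\mathbb Z$, and let $Q$ be its finite kernel. We also apply $\varphi$ to words in $U$ and, linearly, to $\mathbb R^U$. Every letter has $\varphi(a)\ne0$, and we call it *positive* or *negative* accordingly. If $U$ is enlarged or shrunk, $\varphi$ changes only by a nonzero scalar on the common letters.

The model has the following properties.

**(M1)** Since $\ker\pi\cap Q=0$, the kernel of $\pi$ is generated by one element, whose $\varphi$-value is some $M>0$. If $I$ consists of $M$ consecutive integers, $\pi$ maps $\varphi^{-1}(I)\subset\Gamma$ bijectively onto $H$. In particular, $M|Q|=|H|>\kappa V$.

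**(M2)** If $r\in\mathbb Z^U$ and $\varphi(r)=0$, then $|Q|r\in L$. Hence a reduced word cannot contain a positive and a negative letter whose multiplicities both tend to infinity.

**(M3)** For $a,b\in U$, (M2) gives $|Q|(\varphi(b)a-\varphi(a)b)\in\mathbb Z^n$. So the vectors $a/\varphi(a)-b/\varphi(b)$ have a fixed common denominator, and their $\ell^1$-norms are at most $2$. They therefore all vanish outside a set $J$ of boundedly many coordinates. For $j\notin J$, the number $\rho_j=a_j/|\varphi(a)|$ is independent of $a\in U$, and $\sum_{j\notin J}\rho_j\le1$.

### 6.2. Two words account for almost all of $m$

**Proposition 9.** *Along a subsequence, there are a set of heavy letters as in §6.1 and words $z^+,z^-$ in these letters, possibly empty, such that:*

1. *each of $z^+,z^-$ is a subword of a reduced word in $\mathcal F$;*
2. *the letters of $z^+$ are positive, those of $z^-$ are negative, and all their multiplicities are at least $\kappa V$ for a fixed $\kappa>0$;*
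3. *$|m|\le|z^+|+|z^-|+3\varepsilon V$.*

*Proof.* **Choice of the words.** Fix $\delta>0$ with $172\delta^{1/6}\le\varepsilon$. Let $U_0$ be the set of letters occurring more than $\delta V$ times in some $x^j$. It is nonempty by (7), and $|U_0|\le4/\delta$ by Lemma 5. Take its model, with map $\varphi_0$. Among the words $x^j$, choose $x^*$ maximizing $\sum_{a\in U_0}x^j_a|\varphi_0(a)|$.

Order the coordinates so that $m_1\ge m_2\ge\cdots$, and put $m_j=0$ for $j>n$. We may assume that $m_j/V\to\mu_j$ for each fixed $j$. By (8), $\sum\mu_j\le76$. Let $k$ be least with $\sum_{j>k}\mu_j\le\varepsilon$. Consider the finite list $\mathcal X=(x^*,x^1,\dots,x^k)$.

By (6) and Lemma 1(c), along a subsequence each word of $\mathcal X$ either has length $o(V)$ or has boundedly many distinct letters. So there is a set $U\supseteq U_0$ of heavy letters, of fixed size, such that each $x\in\mathcal X$ has only $o(V)$ letters outside $U$, counted with multiplicity. We may assume that the limits
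$$\xi(x)=\lim\,(x_a/V)_{a\in U}\qquad(x\in\mathcal X)$$
exist. Take the model of $U$. By (M2), each $\xi(x)$ is supported on letters of one sign.

Among the $x\in\mathcal X$ with $\varphi(\xi(x))>0$, choose one maximizing this number. Let $z^+$ be its subword consisting of all copies of the letters with $\xi_a(x)>0$. If there is no such $x$, let $z^+$ be empty. Define $z^-$ in the same way using $-\varphi$. Properties 1 and 2 hold.

For property 3, we split the coordinates into three groups, using the set $J$ of (M3).

**Coordinates $j>k$ in $J$.** There are boundedly many of these. They contribute at most $(\varepsilon+o(1))V$ to $|m|$, by the choice of $k$.

**Coordinates $j>k$ outside $J$.** The letters outside $U_0$ contribute at most $\varepsilon V$ in total to $\sum_jw_j(x^j)$, by (7). The letters in $U_0$ contribute to $m_j=w_j(x^j)$ the amount
$$\rho_j\sum_{a\in U_0}x^j_a|\varphi(a)|\ \le\ \rho_j\sum_{a\in U_0}x^*_a|\varphi(a)|\ \le\ \rho_j\bigl(\varphi(z^+)+|\varphi(z^-)|+o(V)\bigr).$$
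The right side equals $w_j(z^+)+w_j(z^-)+\rho_j\,o(V)$, where the $o(V)$ does not depend on $j$. These errors sum to $o(V)$.

**Coordinates $j\le k$.** It remains to show that $m_j\le w_j(z^+)+w_j(z^-)+o(V)$ for each of these finitely many $j$. Put $x=x^j$ and $\xi=\xi(x)$. If $\xi=0$, then $m_j=o(V)$. Otherwise, by symmetry, assume $\varphi(\xi)>0$. Let
$$\zeta=\lim z^+/V,\qquad\lambda=\varphi(\xi)/\varphi(\zeta)\in(0,1],\qquad v=\lambda\zeta-\xi.$$
Then $v$ lies in the hyperplane $\Pi=\{r\in\mathbb R^U:\varphi(r)=0\}$.

For each coordinate $l$, consider the linear form $f_l(r)=\sum_ar_aa_l$ on $\Pi$. For a fixed $b\in U$,
$$f_l(r)=\sum_a r_a\varphi(a)\Bigl(\frac{a_l}{\varphi(a)}-\frac{b_l}{\varphi(b)}\Bigr).$$
By (M3), all the $f_l$ belong to a fixed finite set $\Phi$ of rational forms. We may assume that $f_j$ is fixed. We may also assume that for every $f\in\Phi$ the quantity
$$\min\{(m_l-w_l(x))/V:f_l=f\}$$
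converges in $[0,\infty]$, where $\min\emptyset=\infty$. Let $\Phi_0$ be the set of forms for which the limit is $0$. It contains $f_j$.

For $f\in\Phi_0$ and a minimizing coordinate $l$,
$$Vf(v)=\lambda w_l(z^+)-w_l(x)+o(V)\le m_l-w_l(x)+o(V)=o(V).$$
Hence $f(v)\le0$.

Suppose that $f_j(v)<0$. Then $v$ solves the fixed homogeneous rational system
$$r\in\Pi,\qquad f_j(r)<0,\qquad f(r)\le0\ \ (f\in\Phi_0),\qquad r_a\ge0\ \text{ whenever }\xi_a=0 .$$
So the system has an integer solution, and by (M2) it has a fixed solution $r\in L$.

In late terms, $x+r$ is a word of the same class as $x$. Passing from $x$ to $x+r$ decreases coordinate $j$ of the weight, and increases no coordinate $l$ with $f_l\in\Phi_0$. Every other coordinate changes by $O(1)$, while its slack $m_l-w_l(x)$ is at least a fixed positive multiple of $V$. Thus $x+r\in\mathcal F$ and $T(x+r)\subseteq T(x)\setminus\{j\}$, contradicting (4).

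Therefore $f_j(v)=0$, which says that $m_j=w_j(x)=\lambda w_j(z^+)+o(V)$.

Adding the three groups gives $|m|\le|z^+|+|z^-|+(2\varepsilon+o(1))V$. ∎

Put $\ell=|z^+|+|z^-|$. Then
$$\ell\ge V-c-3\varepsilon V. \tag{11}$$
From now on, $U$ is the set of letters of $z^+$ and $z^-$, and $\Gamma,L,\varphi,Q,H,M$ refer to its model. By symmetry, assume that $z^+$ is nonempty, and choose the sign of $\varphi$ so that its letters are positive. Put
$$\alpha=\varphi(z^+),\qquad\beta=-\varphi(z^-).$$

We need one more property of the model.

**(M4)** Let $z$ be one of $z^\pm$, and let $0\le\lambda\le1$. Every $\gamma\in\Gamma$ with $\varphi(\gamma)=\lambda\varphi(z)$ is represented by a vector $\lambda z+O(1)$ in $\mathbb Z^U$, uniformly in $\gamma$ and $\lambda$.

Indeed, $\gamma-\lfloor\lambda z\rfloor$ has bounded $\varphi$-value, so it lies in a fixed finite subset of $\Gamma$.

### 6.3. The letters of $U$ generate $G$

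Suppose first that $z^-$ is nonempty. By (M2), there is a fixed $r^0\in L$ with all entries positive. If $j$ is active for $U$, then $w_j(r^0)$ is a positive integer. Each letter of $U$ is at most $m/(\kappa V)$, so
$$m_j\ge\kappa V/|r^0|\quad\text{for every active }j. \tag{12}$$

We claim that
$$\alpha+\beta\le M+o(V). \tag{13}$$
Otherwise, along a subsequence, there is a fixed $\lambda_0<1$ such that $[-\lambda_0\beta,\lambda_0\alpha]$ contains $M$ consecutive integers. Apply (M1) and (M4), and add a fixed multiple of $r^0$ to make all entries nonnegative. We find that every element of $H$ is the class of a word $y$ in $U$ with $w_j(y)\le\lambda_0m_j+O(1)$, uniformly in $j$. The index of $H$ is at most $1/\kappa$. In view of (12), this contradicts Lemma 4. So (13) holds.

A class in $\Sigma(z^+)\cap\Sigma(z^-)$ equals $\pi(\gamma)=\pi(\gamma')$ with $0\le\varphi(\gamma)\le\alpha$ and $-\beta\le\varphi(\gamma')\le0$. The difference of these two values is a multiple of $M$. So either $\varphi(\gamma)=0$ or $M-\beta\le\varphi(\gamma)\le\alpha$. By (13), there are only $o(V)$ such classes. Lemma 1(b) now gives
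$$|H\setminus\bar A|\ge\ell-o(V).$$
If $z^-$ is empty, the same inequality follows directly from Lemma 1(b).

If $H$ were proper, Lemma 8 would give $V-c\ge\ell+V/8-o(V)$, contrary to (11). So in both cases
$$H=G,\qquad V=M|Q|.$$

### 6.4. The case where $z^-$ is nonempty

Since $H=G$, every coordinate is active. So (12) holds for all $j$.

If $c/V$ were bounded away from zero along a subsequence, Lemma 3 applied to $\bar A$ would give a word of class $[m]$ and bounded length. By (12), it would lie in $\mathcal F$ and have empty tight set, which is impossible. Hence $c=o(V)$.

By (11) and (13),
$$(1-4\varepsilon)V\le\ell\le\alpha+\beta\le V/|Q|+o(V).$$
Thus $Q=0$, so $\varphi$ is an isomorphism and distinct letters have distinct $\varphi$-values. Also $\alpha+\beta-\ell\le5\varepsilon V$. The letters with $|\varphi(a)|=1$ therefore have total multiplicity at least $(1-9\varepsilon)V$ in $z^+$ and $z^-$.

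By (10), a single letter cannot account for this. So there are letters $a,b$ with $\varphi(a)=1$ and $\varphi(b)=-1$. Then $a+b$ is a nonnegative integer vector with coordinate sum $2$, and $a$ has at most two nonzero coordinates. But $[a]$ generates $G$, so all $n\ge3$ coordinates of $a$ are nonzero. This is a contradiction.

### 6.5. The case where $z^-$ is empty

Write $z=z^+$. Every $z_a$ with $a\in U$ is at least a fixed positive multiple of $\alpha$. So (M4) gives a fixed $C>0$ such that every $\gamma\in\Gamma$ with $C\le\varphi(\gamma)\le\alpha-C$ is represented by a nonempty subword of $z$.

No such subword has class zero, so the generator of $\ker\pi$ in (M1) is not in this range. As $M\to\infty$, this forces $M>\alpha-C$. Hence $\pi$ is injective on the range, and
$$|\Sigma(z)|\ge|Q|\alpha-O(1).$$
By Lemma 1(a), at most $|U|+1$ elements of $\Sigma(z)$ lie in $\bar A$. Using (11), we get $|Q|\alpha\le V-c+O(1)\le\ell+4\varepsilon V$. Equivalently,
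$$\sum_{a\in U}z_a\bigl(|Q|\varphi(a)-1\bigr)\le4\varepsilon V.$$

Since $\ell>4\varepsilon V$, it follows that $Q=0$ and that there is a unique letter $a$ with $\varphi(a)=1$. Its multiplicity $K=z_a$ satisfies
$$K\ge\ell-4\varepsilon V\ge V-c-7\varepsilon V\ge V/10 .$$
The class $[a]$ generates $G$, so all coordinates of $a$ are positive. By (10), $K<3V/4$.

Call an integer $s\in[1,V/4]$ *good* if $-s[a]$ is the class of a letter. That letter is then the vector of fractional parts $(\{-sa_j\})_j$. Of the $V-c-1$ classes outside $\bar A$, exactly $K-1$ are $2[a],\dots,K[a]$. These differ from the classes $-s[a]$, because $K<3V/4$. Hence
$$\text{at most }7\varepsilon V\text{ integers in }[1,V/4]\text{ are not good.} \tag{14}$$

In particular, $|\bar A|\ge V/5$. By Lemma 3, the class $K[a]$ is represented by a word $y$ of length at most $10$. The word $a^K$ is reduced and $K>10$, so $w(y)\le Ka$ is impossible. Thus $Ka_l<10$ for some $l$, and
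$$0<a_l<100/V.$$

Put $S=\lfloor V/1000\rfloor$. For $1\le s\le S$, we have $\{-sa_l\}>9/10$. Since $n\ge3$, there is $j\ne l$ with $0<a_j\le1/2$. Letters have coordinate sum $1$, so every good $s\le S$ satisfies
$$\{-sa_j\}<1/10 .$$

Let $u=\lceil1/(10a_j)\rceil$, so that $1/10\le ua_j<6/10$. If $s\le S$ is good, then $sa_j>9/10$, and hence $s>u$. Moreover,
$$\{-(s-u)a_j\}=\{-sa_j\}+ua_j\in[1/10,\,7/10),$$
so $s-u$ is not good. Therefore at least $S/2$ integers in $[1,S]$ are not good. Since $S/2>7\varepsilon V$, this contradicts (14).

Both cases are impossible, so $V_0$ exists. It does not depend on the field, because criticality does not. Only finitely many configurations satisfying (3) have $V<V_0$. This proves Theorem A. ∎

**Proof of Corollary C.** Let $\mathfrak m$ be the homogeneous maximal ideal of $R$. Since $R$ is a domain, $H^0_{\mathfrak m}(R)=0$. So all local cohomology of $R$ vanishes in degrees $N\ge\operatorname{reg}R$. In those degrees the Hilbert function $|N\mathcal A|$ equals the Hilbert polynomial.

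The Čech complex on the vertex monomials shows that $H^1_{\mathfrak m}(R)$ has a basis indexed by $\bigl(\bigcap_j(B+\mathbb Ze_j)\bigr)\setminus B$. Its vanishing in degree $N$ is exactly (1). Now apply Theorems A and B. ∎
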